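\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\al}{\alpha}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ld}{\Lambda}
\newcommand{\ft}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\TT}{\mathcal T}
\newcommand{\Sy}{\mathcal S}
\newcommand{\MM}{\mathcal M}
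\newcommand{\VV}{\mathcal V}
\newcommand{\w}{\mathsf w}
\newcommand{\vv}{\mathsf v}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\fm}{\mathfrak m}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The well-posedness threshold for the periodic cubic 4NLS]
{The well-posedness threshold for the periodic cubic fourth order NLS in negative Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q55}
\keywords{fourth order nonlinear Schr\"odinger equation; normal form reduction; approximate Lax pair; ill-posedness}

\begin{abstract}
We study the renormalized cubic fourth order nonlinear Schr\"odinger equation (4NLS) on the circle and show that $s=-\frac23$ is the threshold for its well-posedness in $H^s(\T)$. Earlier work left open the range $-\frac76\le s<-\frac13$.
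(i) For $s>-\frac23$ we prove global well-posedness: the solution map on smooth data extends continuously to $H^s(\T)$. The main tool is an approximate Lax pair attached to each large frequency.
(ii) For $s<-\frac23$ we prove that no such extension exists, even with values in space-time distributions. The obstruction is an infinite chain of six-wave resonances which carries information from arbitrarily high frequencies to a fixed one. The endpoint $s=-\frac23$ is not decided.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The renormalized cubic fourth order NLS}
We consider the Cauchy problem
\begin{equation}\label{4NLS}
i\dt u=\dx^4u+\nu F(u),\qquad F(u)=\Big(|u|^2-2\fint|u|^2\Big)u,\qquad u|_{t=0}=u_0,
\end{equation}
on $\T=\R/(2\pi\Z)$, where $\nu=\pm1$ and $\fint$ is the mean over $\T$. Smooth data have smooth global solutions, which conserve the mass $\fint|u|^2$; see \cite{OTz}. Multiplication by $e^{-2i\nu t\fint|u|^2}$ turns them into solutions to
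\begin{equation}\label{4NLS0}
i\dt u=\dx^4u+\nu|u|^2u.
\end{equation}
Below $L^2(\T)$ this equivalence is lost, and \eqref{4NLS} is the equation for which a solution theory is possible.

Oh and Wang \cite{OW} constructed global solutions to \eqref{4NLS} in $H^s(\T)$ for $s>-\frac9{20}$. For $s>-\frac13$ they proved continuous dependence and uniqueness among limits of smooth solutions. Kwak \cite{Kw} studied the local theory at $s=-\frac13$, and Brun, Li, Liu, and Zine \cite{BLLZ} proved global well-posedness there. Oh, Tzvetkov, and Wang \cite{OTW} solved \eqref{4NLS} almost surely for white noise data. In the opposite direction, Choffrut and Pocovnicu \cite{CP} proved norm inflation for $s<-\frac76$. The range $-\frac76\le s<-\frac13$ is recorded as open in \cite{BLLZ}.

\subsection{Main results}
We settle this range, except for one value of $s$.

\begin{theorem}[Global well-posedness]\label{THM:1}
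Let $-\frac23<s<0$ and $T>0$. The solution map of \eqref{4NLS} on smooth data extends uniquely to a continuous map
\[H^s(\T)\to C([-T,T];H^s(\T)).\]
The extension is bounded on each ball of $H^s(\T)$. On each ball it is also H\"older continuous for the norms of $H^{-1}(\T)$ and $C([-T,T];H^{-1}(\T))$.
\end{theorem}

As in \cite{KT,KV}, a solution here means a limit of smooth solutions. The nonlinearity is then the distributional limit of the smooth nonlinearities. Theorem \ref{THM:1} contains the enhanced uniqueness of \cite{OW}: two limits in $C([-T,T];H^s)$ of smooth solutions agree if their data agree. In particular, the solutions of \cite{OW} are unique in this sense throughout their range $s>-\frac9{20}$. The theorem also applies deterministically to white noise data, which lie in $H^s(\T)$ for all $s<-\frac12$.

The oscillation argument of Guo and Oh \cite{GO} gives the following consequence.

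\begin{corollary}\label{COR}
Let $-\frac23<s<0$, and let smooth data converge in $H^s(\T)$ to $u_0\notin L^2(\T)$. Then the corresponding solutions to \eqref{4NLS0} converge to $0$ in $\mathcal D'(\R\times\T)$.
\end{corollary}

Indeed, the solutions to \eqref{4NLS} converge by Theorem \ref{THM:1} and the masses tend to infinity, so the Riemann--Lebesgue lemma applies. Our second result shows that the exponent in Theorem \ref{THM:1} cannot be lowered.

\begin{theorem}[Ill-posedness]\label{THM:2}
Let $s<-\frac23$ and $T>0$. There exist $u_0\in H^s(\T)$ of arbitrarily small norm and two sequences $u^k,\wt u^k$ of smooth solutions to \eqref{4NLS} with the following properties. Both $u^k(0)$ and $\wt u^k(0)$ converge to $u_0$ in $H^s(\T)$, but $u^k-\wt u^k$ does not converge to $0$ in $\mathcal D'((0,T)\times\T)$.
\end{theorem}

Let us explain the exponent heuristically. A mode $n$ with $|n|\sim N$ has amplitude up to $N^{-s}$ and rotates at the rate $n^4-\nu|\ft u(n)|^2$. To control its phase, one must know the action $|\ft u(n)|^2$ up to a bounded error. This point of view goes back to Takaoka and Tsutsumi \cite{TT}. One normal form reduction leaves six-linear terms in the equation for the action, with coefficients as large as $N^{-2}$. Their size is $N^{-6s-2}$, which explains the earlier threshold $-\frac13$.

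The largest coefficients come from nearby frequencies. There the equation resembles the integrable cubic NLS \cite{ZS}. Kodama \cite{Ko} observed that integrability survives the first order corrections to that model. We give a quantitative version of his observation for rough solutions: for each large frequency we construct a Lax pair of Zakharov--Shabat type whose curvature is quintic with coefficient $N^{-4}$. This yields a modified action which varies by $N^{-6s-4+}$.

The coefficient $N^{-4}$ is attained by explicit six-wave resonances. For $s<-\frac23$ they form a chain of increasingly stiff pendula, and this chain transmits an impulse from infinity.

We also use correction terms as in the $I$-method \cite{CKSTT1}, and a gauge transform in the spirit of \cite{Tao}. The large frequency parameter in Section \ref{SEC:apriori} plays the role of the $H^s_M$-norm in \cite{OW}. Chains of resonant sets were used in \cite{CKSTT2} for a different purpose.

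\begin{remark}
We do not decide the case $s=-\frac23$. Our proof of Theorem \ref{THM:1} loses an arbitrarily small power in Lemma \ref{LEM:Str}, and logarithms elsewhere. The lossless Strichartz estimates of \cite{DFGGL} concern the parabola. An analogue for the quartic curve would be a natural first step.
\end{remark}

Section \ref{SEC:not} contains the notation and a Strichartz estimate. In Section \ref{SEC:NF} we eliminate the frequencies above a given scale, and in Section \ref{SEC:apriori} we deduce global bounds. Section \ref{SEC:uniq} proves Theorem \ref{THM:1}, assuming Proposition \ref{PROP:key}. That proposition is proved in Section \ref{SEC:Lax}. Section \ref{SEC:ill} proves Theorem \ref{THM:2} and is independent of the preceding analysis.

\section{Notations, function spaces, and their basic properties}\label{SEC:not}

\subsection{Notations}
Put $D=-i\dx$, $\Box=i\dt-D^4$, and $g^\circ=g-\fint g$. We write $\dx^{-1}g$ for the mean-zero primitive of $g^\circ$. This operator maps $L^1(\T)$ to $L^\infty(\T)$. Divided differences are denoted by $\omega[x,y]=(\omega(x)-\omega(y))/(x-y)$, and $\vv(n,n')$ is the divided difference of $n^4$. For $n=n_1-n_2+n_3$ and $k_j=n_j-n_2$,
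\begin{equation}\label{phi}
\phi:=n_1^4-n_2^4+n_3^4-n^4=-k_1k_3Q,\qquad Q=n_1^2+n_2^2+n_3^2+n^2+2(n_1+n_3)^2.
\end{equation}

Fix a smooth even $\chi$, nonincreasing on $\R_+$, equal to $1$ on $[-1,1]$, and supported in $[-2,2]$. Put $\chi_K(n)=\chi(n/K)$ and $S_K=\chi_K(D)$. A \emph{scale} is a power of a large absolute constant $\Ld$. In descriptions of Fourier supports, $C$ is an absolute constant with $C^{10}\ll\Ld$. Implicit constants may depend on $\Ld$.

\subsection{Function classes}
Fix $\frac12<\s<\frac23$, $A\ge1$, a scale $K_0$, and $0<T\le1$. Space-time norms are taken on $[0,T]\times\T$. Put $\al=\al(K)=AK^\s$. We consider smooth solutions $u$ such that
\begin{equation}\label{H}\tag{H}
\max\big(\|S_Ku\|_{L^\infty_tL^2_x},\|S_Ku\|_{L^6_{t,x}}\big)\le\al\le K^{5/6}\qquad\text{for all scales }K\ge K_0.
\end{equation}
At scale $K$ we write $g=O_d(c)$ if
\[\|g\|_{L^p_tL^q_x}\les c\,\al^dK^{\frac d2-\frac2p-\frac1q}\qquad\text{whenever }1\le q\le p\le\infty\text{ and }\tfrac2p+\tfrac1q\le\tfrac d2.\]
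For $d\le6$ we write $g=R_d(c)$ if $g=O_d(c)+g'$ with $\|g'\|_{L^{6/5}_{t,x}}\les c\,\al^dK^{(d-5)/2}$. If $d=6$ we also require $\|g'\|_{L^1_{t,x}}\les c\,\al^6$. Thus $R_5(c)$ is simply the bound $c\al^5$ in $L^{6/5}_{t,x}$.

The inequalities of Bernstein and H\"older give $S_Ku=O_1(1)$ and
\begin{equation}\label{rules}
\begin{gathered}
O_d(c)O_e(c')=O_{d+e}(cc'),\qquad O_d(c)R_e(c')=R_{d+e}(cc'),\\
O_{d+2}(c)\subset O_d(cK\al^2),\qquad R_{d+2}(c)\subset R_d(cK\al^2).
\end{gathered}
\end{equation}

\subsection{Multipliers}
Let $\Sy$ be the class of smooth symbols $m(n_1,\dots,n_d)$ supported in $|n_j|\le C\Ld^2K$ with $|\partial^\gamma m|\les K^{-|\gamma|}$. Our bounds involve only finitely many derivatives. Put
\[\TT_m(g_1,\dots,g_d)=\sum m(n_1,\dots,n_d)\prod_j\ft g_j(n_j)e^{in_jx}.\]
A bar over an argument means that its factor is conjugated. For real symmetric $\beta$ put $\rho_\beta=\TT_\beta(u,\bar u)$.

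If $m\in\Sy$ vanishes on a hyperplane $\{\ell=0\}$, then $m/\ell\in K^{-1}\Sy$. A symbol defined on such a hyperplane is extended with the cutoff $\chi_K(\ell)$.

The operator $\TT_m$ averages products of translates against a kernel with $\int(1+K|y|)|\check m(y)|\,dy\les1$. Hence it obeys the product rules in \eqref{rules}. Suppose that $W$ is real, $\fint W=0$, and $\dx W=O_2(K^{-3})$. Then
\begin{equation}\label{cov}
\|W\|_{L^\infty_{t,x}}\les K^{-3}\al^2,\qquad e^{i(W(x-y)-W(x))}-1=O_2(K^{-3}|y|).
\end{equation}
So factors $e^{\pm iW}$ may be moved from the arguments of $\TT_m$ to the outside, at the cost of an error with an additional factor $O_2(K^{-4})$. We call this \emph{covariance}.

\subsection{Pairs of solutions}\label{SUB:pairs}
Given $\delta>0$, give the algebra $\mathbb C^2$ the submultiplicative norm
\[|(x,y)|_\delta=\max(|x|,|y|)+\delta^{-1}|x-y|.\]
We may regard a pair of solutions as one $\mathbb C^2$-valued solution. Sections \ref{SEC:NF} and \ref{SEC:Lax} use only algebraic identities, Parseval's identity, the inequalities of H\"older, Young, and Bernstein, convergent power series, and contractions. All of these remain valid, up to absolute constants, when $|\cdot|$ is replaced by $|\cdot|_\delta$.

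Hence the results of those sections hold for pairs which satisfy \eqref{H} in this norm, with constants independent of $\delta$. Each bound then includes the same bound, multiplied by $\delta$, for the difference of the two components.

\subsection{Strichartz estimate}
\begin{lemma}\label{LEM:Str}
Let $g$ have frequencies $|n|\le2K$. Suppose that $\|g\|_{L^\infty_tL^2_x}\le B$ and $\|\Box g\|_{L^1_tL^2_x}\le E$. Then for every $\eps>0$,
\[\|g\|_{L^6_{t,x}}\les K^\eps\big(B+B^{\frac{11}{12}}E^{\frac1{12}}\big).\]
If all frequencies satisfy $|n|\sim K$, then $\|g\|_{L^6_{t,x}}\les K^\eps(B+K^{-\frac13}B^{\frac56}E^{\frac16})$.
\end{lemma}

\begin{proof}
We use \cite[Theorem 2.2]{BD}. It states the following for frequencies forming an $L^{-1}$-separated subset of a compact $C^2$ plane curve of positive curvature. The normalized $L^6$ norm of an exponential sum on a ball of radius $\ges L^2$ is at most $C_\eps L^\eps$ times the $\ell^2$ norm of the coefficients.

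Apply this to the points $(n/L,n^4/L^4)$ with $|n|\sim L$. By periodicity, a free solution with these frequencies and unit mass has $L^6$ norm $\les L^{-1/3+\eps}$ on time intervals of length $L^{-2}$.

Let $g_L$ be the part of $g$ with $|n|\sim L$. Split $[0,T]$ into $O(L^2+E/B)$ intervals of length at most $L^{-2}$, on each of which $\int\|\Box g\|_{L^2}\le B$. Duhamel's formula gives
\[\|g_L\|_{L^6}^6\les L^\eps(B^6+L^{-2}B^5E).\]
Bernstein's inequality gives $\|g_L\|^6_{L^6}\les L^2B^6$. Take the better bound and sum over dyadic $L$.
\end{proof}

\section{Normal form reductions}\label{SEC:NF}

Frequencies far above $K$ act on lower frequencies through a large, rapidly oscillating potential. We remove it by a gauge transform, which leaves a small magnetic potential. Throughout this section we assume \eqref{H}.

\begin{definition}
(i) A real mean-zero function $W$ is a \emph{gauge} at scale $K$ if $\dx W=O_2(K^{-3})$ and there is a function $\w$ with
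\[\w=e^{iW}S_{\Ld^3K}u+O_3(K^{-4}),\qquad \Box\w=R_3(1).\]

(ii) A function $a$ is \emph{fast} at scale $K$ if there are real mean-zero functions $a_0=a,a_1,a_2,\dots$, with frequencies at most $K/2$, such that, uniformly in $j$,
\begin{equation}\label{fast}
a_j=O_2\big(K^{-3}(\Ld K^3)^{-j}\big),\qquad \dt a_{j+1}+\dx a_j=\dx R_4\big(K^{-7}(\Ld K^3)^{-j}\big).
\end{equation}
Symbols acting on such a function are always supported in $|n_j|\le CK$.

(iii) A function is \emph{conservative} if it equals $\dt q+\dx p+r$ with real $q=O_4(K^{-4})$, $p=O_4(K^{-1})$, and $r=R_6(K^{-4})$.
\end{definition}

Let $\MM(a)u=-\sum_{j=0}^3D^j(aD^{3-j}u)$ be the part of $(D-a)^4u$ which is linear in $a$. Its symbol is $-\vv(k+n,n)$, where $k$ and $n$ are the frequencies of $a$ and $u$.

\begin{proposition}\label{PROP:elim}
Let $K_0$ exceed an absolute constant. At each scale $K\ge K_0$ there are a gauge $W$, a fast function $a$, and a function $w$ with frequencies at most $2K$, such that
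\begin{align}
w&=e^{iW}S_Ku+O_3(K^{-4}),\label{w1}\\
\Box w&=e^{iW}S_K\big(\nu F(S_{\Ld K}u)+\MM(a)u\big)+R_5(K^{-4}).\label{w2}
\end{align}
All implicit constants are absolute.
\end{proposition}

By \eqref{cov} and Bernstein's inequality, it follows that
\begin{equation}\label{w3}
\|w-S_Ku\|_{L^\infty_tL^2_x\cap L^6_{t,x}}\les K^{-3}\al^3,\qquad \|\Box w\|_{L^{6/5}_tL^2_x}\les\al^3.
\end{equation}

\subsection{Cubic and quartic terms}
In the next two lemmas, $W$ is a gauge, $a$ is fast, and $m\in\Sy$.

\begin{lemma}\label{LEM:cubic}
Each of $K^{-4}e^{iW}\TT_{\phi m}(u,\bar u,u)$ and $K^2e^{iW}\TT_m(\dx a,u)$ has the form $\Box g+R_5(K^{-4})$. Here $g=O_3(K^{-4})$, and its frequencies are among the output frequencies allowed by $m$. This also holds if $a$ is fast at scale $\Ld K$.
\end{lemma}

\begin{proof}
By covariance we may drop $e^{iW}$ and replace $u$ by $\w$. For the first term take $g=K^{-4}\TT_m(\w,\bar\w,\w)$. For the second, use the identity
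\[\Box\TT_m(b,\w)=i\TT_m(\dt b,\w)+i\TT_{m\vv}(\dx b,\w)+\TT_m(b,\Box\w),\qquad \vv=\vv(k+n,n),\]
and take $g=iK^2\sum_{j\ge0}\TT_{m\vv^j}(a_{j+1},\w)$. By \eqref{fast}, the main terms of $\Box g$ telescope to $K^2\TT_m(\dx a,\w)$. All series converge geometrically, since $|\vv|\ll\Ld K^3$ on the support. If $a$ is fast at scale $\Ld K$, use $|\vv|\ll\Ld(\Ld K)^3$ instead.
\end{proof}

\begin{lemma}\label{LEM:quartic}
Let $m$ be real. Then $K^3\Im\TT_m(a,u,\bar u)$ is conservative. So is $\Im\TT_m(u,\bar u,u,\bar u)$, provided that $m$ vanishes for $\max|n_j|\le cK$, with $c>0$ fixed.
\end{lemma}

\begin{proof}
We begin with the quartic term. Symmetrize $m$ under $n_1\leftrightarrow n_3$ and $n_2\leftrightarrow n_4$. Then $2i\Im\TT_m=\TT_{\wt m}$, where $\wt m=m-m(n_2,n_1,n_4,n_3)$. Put
\[\ell=n_1-n_2+n_3-n_4,\qquad \Phi=n_1^4-n_2^4+n_3^4-n_4^4.\]
On $\{\ell=0\}$ the symbol $\wt m$ vanishes where $k_1k_3=0$, and $Q\ges K^2$ on its support. By \eqref{phi},
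\[\wt m=\Phi m_1+\ell m_2,\qquad m_1\in K^{-4}\Sy,\quad m_2\in K^{-1}\Sy.\]
The second term contributes $\dx O_4(K^{-1})$. By covariance, the first contributes
\[i\dt\TT_{m_1}(\w,\bar\w,\w,\bar\w)+R_6(K^{-4}).\]
Divide by $2i$ and take real parts.

For the term with $a$, the corresponding symbol is $m(k,n_1,n_2)-m(-k,n_2,n_1)$. It vanishes when $k=0$ and $\ell:=k+n_1-n_2=0$. So it equals $km_1+\ell m_2$ with $m_1,m_2\in K^{-1}\Sy$, and it remains to treat $K^2\TT_{m'}(\dx a,\w,\bar\w)$ with $m'\in\Sy$. Let $\vv=\vv(n_1,n_2)$. Up to terms containing $\Box\w$,
\[\dt\TT_{m'}(b,\w,\bar\w)=\TT_{m'}(\dt b,\w,\bar\w)+\TT_{m'\vv}(\dx b,\w,\bar\w)-\dx\TT_{m'\vv}(b,\w,\bar\w).\]
Thus $q=-K^2\sum_j\TT_{m'\vv^j}(a_{j+1},\w,\bar\w)$ works, by the same telescoping as before.
\end{proof}

\begin{lemma}\label{LEM:dens}
Suppose that Proposition \ref{PROP:elim} holds at scale $K$. Let $\beta\in\Sy$ be real, symmetric, supported in $|n_j|\le K$, and zero for $\max|n_j|\le cK$. Then $\dt\rho_\beta+\dx\rho_{\vv\beta}$ is conservative.
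\end{lemma}

\begin{proof}
By \eqref{w1} and covariance, replacing $u$ by $w$ changes the expression by a conservative term. Next,
\[\dt\TT_\beta(w,\bar w)+\dx\TT_{\vv\beta}(w,\bar w)=2\Im\TT_\beta(\Box w,\bar w).\]
Insert \eqref{w2} and use covariance again. The renormalization term drops out because $\rho_\beta$ is real. Lemma \ref{LEM:quartic} applies to the other terms.
\end{proof}

\subsection{Proof of Proposition \ref{PROP:elim}}
We use downward induction on $K$. We prove at the same time that the difference $\Theta$ of the gauges at scales $K$ and $\Ld K$ has frequencies at most $K/2$ and satisfies $\dt\Theta=R_2(1)$.

Since $u$ is smooth, we can take $W=a=0$ and $w=S_Ku$ at all sufficiently large scales. Now assume the result above $K$. Put $L=\Ld K$, and let $W^+,a^+,w^+$ be the objects at scale $L$.

\smallskip\noindent\textbf{Step 1: the new potential.}
Put
\[\psi(n_1,n_2)=\big(\chi_{\Ld L}(n_1)\chi_{\Ld L}(n_2)-\chi_L(n_1)\chi_L(n_2)\big)\chi_{K/10}(n_1-n_2),\qquad V=2\rho_\psi^\circ.\]
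On the support of $\psi$ we have $|\vv|\ge L^3$. Apply Lemma \ref{LEM:dens} at scale $\Ld^3K$ to $\beta_j=2\nu\psi\vv^{-j-1}$, whose size is $\les(1+j)^CL^{-3j-3}$. This gives
\[\dt(\rho_{\beta_j}+q_j)+\dx(\rho_{\vv\beta_j}+p_j)=r_j.\]
Define $\Theta_j=-\dx^{-1}S_{K/5}(\rho_{\beta_j}+q_j)$ and $\Theta=\Theta_0$. Then
\begin{align*}
\dt\Theta&=\nu V+S_{K/5}(p_0^\circ-\dx^{-1}r_0)=\nu V+R_4(K^{-4}),\\
\dt\Theta_{j+1}+\dx\Theta_j&=S_{K/5}(p_{j+1}^\circ-q_j^\circ-\dx^{-1}r_{j+1})=R_4\big(K^{-7}(\Ld K^3)^{-j}\big).
\end{align*}
Hence $a_j=S_{K/10}a_j^++\dx\Theta_j$ satisfies \eqref{fast}.

Put $W=W^++\Theta$, and let $W',w'$ be the objects at scale $\Ld^3K$. The difference $W-W'$ has frequencies $\les K$ and time derivative $R_2(1)$. So $\w=e^{i(W-W')}w'$ shows that $W$ is a gauge.

\smallskip\noindent\textbf{Step 2: the gauge transform.}
We have
\[\Box(e^{i\Theta}w^+)=e^{i\Theta}\big(\Box w^+-(\dt\Theta)w^++\MM(\dx\Theta)w^+\big)+O_5(K^{-4}).\]
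By covariance, $\wt w=S_K(e^{i\Theta}w^+)$ satisfies \eqref{w1}, and
\[\Box\wt w=e^{iW}S_K\big(\nu F(S_{\Ld L}u)-\nu Vu+\MM(a^++\dx\Theta)u\big)+R_5(K^{-4}).\]

\noindent\textbf{Step 3: the nonresonant terms.}
The last expression differs from \eqref{w2} by $e^{iW}$ times
\[\nu S_K\big(F(S_{\Ld L}u)-F(S_Lu)-Vu\big)+S_K\MM\big((1-S_{K/10})a^+\big)u.\]
In the first term the means cancel, leaving the cubic symbol
\[\nu\chi_K(n)\Big(\prod_j\chi_{\Ld L}(n_j)-\prod_j\chi_L(n_j)-\psi(n_1,n_2)-\psi(n_3,n_2)\Big).\]
Suppose $|k_1|\le K/10$ and $|n|\le2K$. Then $|n_3|\le3K$, so the first three terms cancel and the fourth is zero. The same holds with the indices $1$ and $3$ exchanged. The symbol also vanishes if $\max|n_j|\le L$. Hence it lies in $K^{-4}\phi\,\Sy$.

The symbol of the second term vanishes for $|k|\le K/10$, so it lies in $K^2k\,\Sy$. Lemma \ref{LEM:cubic} applies to both terms. Subtracting the resulting functions $g$ from $\wt w$ defines $w$.

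\smallskip\noindent\textbf{Step 4: the constants.}
We distinguish four constants:
\begin{itemize}
\item $C_1$, in the bounds for $\dx W$, $a_j$, and $\dt\Theta$;
\item $C_2$, in \eqref{w1};
\item $C_3$, in the second part of \eqref{fast};
\item $C_4$, in \eqref{w2}.
\end{itemize}
Since $\al(\Ld K)\le\Ld^{2/3}\al(K)$, the classes $O_2(K^{-3})$, $O_3(K^{-4})$, $R_4(K^{-7})$, and $R_5(K^{-4})$ gain a factor $\Ld^{-1/2}$ in passing from scale $\Ld K$ to scale $K$. The inherited terms are only multiplied by $e^{i\Theta}$ and by cutoffs. They therefore contribute at most $C_i/2$ to $C_i$.

Every other contribution to $C_i$ is of one of two kinds. It is bounded in terms of $C_1,\dots,C_{i-1}$, or it enters through an inclusion in \eqref{rules} with a spare factor $\al^2K^{-2}\le K_0^{-1/3}$. For example, $q_j$ enters $C_1$ in this way, $r_j$ enters $C_3$ in this way, and so does the error of \eqref{w2} in the bound for $\Box\w$. Choosing $C_1,C_2,C_3,C_4$, and then $K_0$, closes the induction. \qed

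\subsection{Low frequencies}
\begin{lemma}\label{LEM:low}
If implicit constants may depend on $A$ and $K_0$, then Lemmas \ref{LEM:quartic} and \ref{LEM:dens} hold without the assumption that the symbol vanishes at low frequencies.
\end{lemma}

\begin{proof}
Only the quartic term is affected. Write $\wt m=k_1k_3m_0+\ell m_2$ with $m_0\in K^{-2}\Sy$ and $m_2\in K^{-1}\Sy$. Decompose $k_1k_3m_0$ smoothly into pieces with $\max|n_j|\sim L$, for scales $K_0\le L\les K$, and a remainder supported in $\max|n_j|\les K_0$.

Each piece is $(L/K)^2$ times a symbol at scale $L$, and the proof of Lemma \ref{LEM:quartic} applies to it at that scale. Since $\s>\frac12$, the resulting bounds for $q,p,r$ increase geometrically with $L$, so they can be summed. The remainder contributes $O(K^{-2})$ in $L^\infty_{t,x}$, which is $O_6(K^{-4})$.
\end{proof}

\section{Global a priori bounds}\label{SEC:apriori}

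Fix $-\frac23<s<0$, and choose exponents with
\begin{equation}\label{exps}
\max(|s|,\tfrac12)<\s_2<\s_1<\s<\tfrac23,\qquad 7\s-4<\s_2.
\end{equation}

\begin{proposition}\label{PROP:apriori}
Given $r_0,T_*>0$, there is $K_0$ with the following property. Let $u$ be a smooth solution with $\|u_0\|_{H^s}\le r_0$. Then \eqref{H} holds, with $A=K_0^{1/6}$, on every subinterval of $[-T_*,T_*]$ of length at most $1$. Moreover, for scales $K\ge K_0$ and $|t|\le T_*$,
\begin{equation}\label{tail}
\sum_{|n|>2K}\jb n^{2s}|\ft u(n,t)|^2\les\sum_{|n|\ge K}\jb n^{2s}|\ft u_0(n)|^2+K_0(1+T_*)K^{6\s-4}.
\end{equation}
In particular, $\|u(t)\|_{H^s}\le C(r_0,T_*)$.
\end{proposition}

\begin{proof}
By time reversal we consider positive times. Assume, on an interval of length at most $1$, that \eqref{H} holds and that $\|S_Ku\|_{L^\infty_tL^2_x}\le K^{\s_1}$ for all $K\ge K_0$. We improve both bounds.

Apply Lemma \ref{LEM:Str} to $w$, with $B\les K^{\s_1}$ and $E\les\al^3$, and use \eqref{w3}. At $K=K_0$ we obtain
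\[\|S_{K_0}u\|_{L^6}\les K_0^\eps\big(K_0^{\s_1}+K_0^{11\s_1/12}\al^{1/4}\big)\ll\al(K_0),\]
since $\frac{11}{12}\s<\frac34(\s+\frac16)$. For $K>K_0$, apply the second estimate to $(1-S_{K/\Ld})w$. Since $K^{-1/3}\al^{1/2}\le K^{1/12}\le K^{\s_1/6}$, we get
\begin{equation}\label{ann}
\|(S_K-S_{K/\Ld})u\|_{L^6}\les K^{\s_1+\eps}.
\end{equation}
Summing gives $\|S_Ku\|_{L^6}\le\frac12\al(K)$ if $K_0$ is large.

Next apply Lemma \ref{LEM:dens} at scale $\Ld^2K$ to the density $|S_{\Ld K}u|^2-|S_Ku|^2$, and integrate. On our interval, $\|S_{\Ld K}u\|_{L^2}^2-\|S_Ku\|_{L^2}^2$ varies by
\begin{equation}\label{incr}
O(K^{-3}\al^4+K^{-4}\al^6)=O(K_0K^{6\s-4}).
\end{equation}
This is summable over scales. By conservation of mass, $\|S_Ku\|_{L^2}^2$ varies by $O(K_0)$. Over $[0,T_*]$ these variations add up to give
\[\|S_Ku(t)\|_{L^2}^2\les r_0^2K^{2|s|}+K_0(1+T_*),\]
which is much smaller than $K^{2\s_1}$ if $K_0$ is large.

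Since $u$ is smooth, a continuity argument on successive intervals proves the first assertion. Summing \eqref{incr} with the weights $K^{2s}$ proves \eqref{tail}.
\end{proof}

\section{Uniqueness and continuous dependence}\label{SEC:uniq}

For $z\in\Z$ let $K=K(z)$ be the least scale with $K\ge10|z|$, and put $\gamma=K^{6\s-4}$. In this section and the next, constants may depend on $A$ and $K_0$, so that $\al\sim K^\s$. The following proposition describes the evolution of the mode $z$.

\begin{proposition}\label{PROP:key}
Assume \eqref{H} for a solution, or for a pair as in Subsection \ref{SUB:pairs}. For all large $|z|$ there are functions $Z(t)$ and $\Omega(t)$, with $\Omega$ real, and a number $\mu_z\ge1$, such that
\begin{gather}
e^{iz^4t}\ft u(z,t)=Z(t)+O(K^{3\s-2}),\qquad \int_0^T|Z'-i\Omega Z|\,dt\les\gamma\mu_z,\label{key1}\\
\int_0^t\Omega\,dt'=t\,\Omega_z^0(u(0))+O(\gamma\log^2K),\qquad \sum_{K(z)=K}\mu_z^2\les\al^2\log^2K.\label{key2}
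\end{gather}
Here $\Omega_z^0$ is a fixed real polynomial of degree at most four, with bounded coefficients, in the Fourier coefficients with $|n|\le K$ and their conjugates.
\end{proposition}

We postpone the proof to Section \ref{SEC:Lax}.

\begin{proof}[Proof of Theorem \ref{THM:1}]
Let $u\ne\wt u$ be smooth solutions with data in a fixed ball of $H^s$. Put $\delta_0=\|u_0-\wt u_0\|_{H^{-1}}$. On $[0,T]$, with $T\le1$, put
\[\delta=\sup_{K\ge K_0}\Big(K^{-\s_1}\|S_K(u-\wt u)\|_{L^\infty_tL^2_x}+K^{-\s}\|S_K(u-\wt u)\|_{L^6_{t,x}}\Big).\]
By Proposition \ref{PROP:apriori}, the pair satisfies \eqref{H} in the norm $|\cdot|_\delta$, after $A$ and $K_0$ are enlarged. Let $K_1$ be a large scale.

\smallskip\noindent$\bullet$ \textbf{High frequencies.}
Solve the equation in \eqref{key1} by Duhamel's formula. By \eqref{key2}, the phase factors $\exp(i\int\Omega)$ of the two solutions differ by $O(\min(1,K^C\delta_0)+\delta)$.

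On the block $\{K(z)=K\}$, the $\ell^2$ norms of the data, of $\gamma\mu_z$, and of the constant $K^{3\s-2}$ are all $O(K^{\s_2})$, by \eqref{exps}. Therefore
\[\sup_t\Big(\sum_{K(z)=K}\big|\ft u(z,t)-\ft{\wt u}(z,t)\big|^2\Big)^{1/2}\les K^{\s_2}\big(\delta+\min(1,K^C\delta_0)\big).\]
The proof of \eqref{ann}, applied to the difference of the two functions $w$, gives
\[\|(S_K-S_{K/\Ld})(u-\wt u)\|_{L^6}\les\delta K^{\s_1+\eps}.\]

\noindent$\bullet$ \textbf{Low frequencies.}
By \eqref{w3} for the pair at scale $K_1$,
\[\|S_{K_1}(u-\wt u)\|_{L^\infty_tL^2_x}\les K_1\delta_0+\delta\big(K_1^{3\s-3}+T^{1/6}K_1^{3\s}\big).\]
Bernstein's inequality gives $\|S_K(u-\wt u)\|_{L^6}\les\delta T^{1/6}K_1^{3\s}$ for $K\le K_1$.

\smallskip
Combining these estimates, for some $c,\theta>0$ we obtain
\[\delta\le C(K_1)\delta_0^\theta+C\delta\big(K_1^{-c}+T^{1/6}K_1^{3\s}\big).\]
Choose $K_1$ large and then $T$ small. It follows that $\|u-\wt u\|_{C([0,T];H^{-1})}\les\delta\les\delta_0^\theta$. By Proposition \ref{PROP:apriori} we can iterate with a uniform time step. This gives a H\"older estimate in $H^{-1}$ on any bounded time interval.

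Finally, let smooth data converge in $H^s$. Their solutions are Cauchy in $C_tH^{-1}$, and their $H^s$ tails are uniformly small by \eqref{tail}. Hence they converge in $C_tH^s$. The limit is independent of the sequence, as one sees by interlacing two sequences. This defines the extension, and a diagonal argument proves its continuity.
\end{proof}

\section{An approximate Lax pair}\label{SEC:Lax}

We now prove Proposition \ref{PROP:key}. Fix a large $z$, and let $W,a,w$ be given by Proposition \ref{PROP:elim} at scale $K=K(z)$. Put
\[\kappa=(12z^2)^{-1/2},\qquad \epsilon=\kappa^2\al^2.\]
Then $\gamma\sim\epsilon^2\al^2$, $K^{-3}\al^2\les\epsilon^2$, and $\epsilon\al\sim K^{3\s-2}\les1$.

We pass to the frame of the wave with frequency $z$. Multiply $u$, $w$, and $\w$ by $e^{-i(zx-z^4t)}$, and then replace $x$ by $x+4z^3t$ in all functions. In terms of the frequency $\xi=n-z$, the operator $\Box$ becomes $i\dt-\omega(D)$, where
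\[\omega(\xi)=\xi\omega_1(\xi)=\xi^2\omega_2(\xi),\qquad \omega_2(\xi)=6z^2+4z\xi+\xi^2.\]
The function classes and the notion of a conservative function are unchanged. In Lemma \ref{LEM:dens}, $\vv$ is replaced by $\omega[\cdot,\cdot]$.

Put $\wt\chi(\xi)=\chi(4\xi/z)$ and $\varphi=\wt\chi(D)w$, with Fourier coefficients $\varphi_\xi$. Define
\[p_0=-2\nu\kappa^2\TT_{\omega_1[\cdot,\cdot]}(\varphi,\bar\varphi)^\circ+2\nu\kappa^2\sum_\xi\omega_2(\xi)|\varphi_\xi|^2.\]

\subsection{Construction of the pair}
\begin{lemma}\label{LEM:Lax}
There are functions $f,g,h$, a real function $p$, and a real function $q$ of $t$ alone, with
\begin{gather*}
\|f-\varphi\|_{L^\infty_tL^2_x}+\kappa^2\|g-\omega_2(D)\varphi\|_{L^\infty_tL^2_x}+\kappa^2\|h-i\dx g\|_{L^2_{t,x}}\les\epsilon^2\al,\\
\|q\|_{L^\infty_t}\les\epsilon^2,\qquad \|p-p_0\|_{L^1_{t,x}}\les\gamma,
\end{gather*}
such that the matrices
\[U=\begin{pmatrix}iq/2&\kappa f\\ \nu\kappa\bar f&-iq/2\end{pmatrix},\qquad
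\VV=\begin{pmatrix}ip/2&\kappa h\\ \nu\kappa\bar h&-ip/2\end{pmatrix}\]
have curvature $\mathcal E=\dt U-\dx\VV+[U,\VV]$ satisfying $\|\mathcal E\|_{L^1_{t,x}}\les\kappa\epsilon^2\al$.
\end{lemma}

\begin{proof}
The curvature bound follows from
\begin{align}
i\dt f+Dh-qh+pf&=R_5(K^{-4}),\label{A}\\
\dt q-\dx p+4\nu\kappa^2\Im(f\bar h)&=R_6(K^{-7}).\label{B}
\end{align}
We first solve these equations with $q$ depending also on $x$.

\smallskip\noindent\textbf{Step 1: the quadratic terms.}
We have $\omega'(y)/y=4(3z^2+3zy+y^2)\ges z^2$. At $y=0$ this equals $\kappa^{-2}$. Hence
\begin{equation}\label{beta}
\beta(y,y)=2\nu\Big(\frac{\chi_{\Ld K}(z+y)^2}{\omega'(y)}-\frac{\kappa^2\wt\chi(y)^2}{y}\Big)
\end{equation}
has no pole. Extend it to a real symmetric symbol $\beta\in K^{-3}\Sy$, and put
\[\pi(\xi_1,\xi_2)=\omega[\xi_1,\xi_2]\beta(\xi_1,\xi_2)+2\nu\kappa^2\omega_1[\xi_1,\xi_2]\wt\chi(\xi_1)\wt\chi(\xi_2).\]

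The function $b=\sum_{j\ge1}(4z^3)^ja_j$ is fast. By \eqref{fast}, in the moving frame it satisfies
\[\dt b=-4z^3\dx a+\dx R_4(K^{-4}).\]
Let $\mathsf m$ be the truncated mass $\fint|S_{\Ld K}u|^2$, computed in the original frame, and set
\[q_2=\rho_\beta-b,\qquad p_2=2\nu\mathsf m-\rho_\pi+4z^3a.\]

\noindent\textbf{Step 2: equation \eqref{A}.}
By \eqref{w1}, \eqref{w2}, and covariance,
\[\Box\varphi+q_2\omega_1(D)\varphi+p_2\varphi=e^{iW}\mathcal C+R_5(K^{-4}).\]
The terms containing $\mathsf m$ cancel, and
\[\mathcal C=\TT_e(u,\bar u,u)+\TT_{e_1}(a,u)+\TT_{e_2}(b,u)\]
with real symbols. Let $\xi$ denote the output frequency. Then
\[e=\nu\wt\chi(\xi)\prod_j\chi_{\Ld K}(z+\xi_j)+\big(\beta(\xi_1,\xi_2)\omega_1(\xi_3)-\pi(\xi_1,\xi_2)\big)\wt\chi(\xi_3).\]
Use $\omega[0,y]=\omega_1(y)$, $\omega_1[0,y]=\omega_2(y)$, and $\omega_1'+\omega_2=\omega'/y$. We find
\[e(y,y,0)+e(0,y,y)=2\nu\chi_{\Ld K}(z+y)^2-\omega'(y)\beta(y,y)-2\nu\kappa^2\wt\chi(y)^2\frac{\omega'(y)}y=0\]
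by \eqref{beta}. So, after symmetrization in $\xi_1$ and $\xi_3$, the symbol $e$ vanishes when $\xi=0$ and $\xi_1\xi_3=0$. On $\{\xi=0\}$ we have $\phi=-\xi_1\xi_3Q$ with $Q\ge z^2$. Therefore
\[e\in K^{-1}\xi\,\Sy+K^{-4}\phi\,\Sy.\]

Up to a cutoff in the frequency $k$ of $a$ or $b$, and with $\xi'=\xi-k$,
\[e_1=4z^3\wt\chi(\xi')-\vv(z+\xi,z+\xi')\wt\chi(\xi),\qquad e_2=-\omega_1(\xi')\wt\chi(\xi').\]
Both vanish at $k=\xi=0$, so they lie in $K^2\xi\,\Sy+K^2k\,\Sy$.

Collect the terms divisible by $\xi$ into $-D\mathcal C'$. Then $\mathcal C'=O_3(K^{-1})$ has the same form as $\mathcal C$, again with real symbols. Lemma \ref{LEM:cubic} applies to the other terms and gives
\[e^{iW}\mathcal C=-D(e^{iW}\mathcal C')-\Box f_3+R_5(K^{-4}),\qquad f_3=O_3(K^{-4}),\]
where $f_3$ has frequencies $\les K$. Thus
\[f^1=\varphi+f_3,\qquad h^1=-\omega_1(D)f^1+e^{iW}\mathcal C'\]
satisfy \eqref{A} with $(q_2,p_2)$. Equation \eqref{A} remains true if we add $O_4(K^{-7})$ to $q_2$ and $R_4(K^{-4})$ to $p_2$.

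\smallskip\noindent\textbf{Step 3: equation \eqref{B}.}
A direct computation gives
\begin{equation}\label{Im}
\Im(f^1\overline{h^1})=-\tfrac12\dx\TT_{\omega_1[\cdot,\cdot]}(f^1,\overline{f^1})+\Im\big(\wt\chi(D)u\cdot\overline{\mathcal C'}\big)+O_6(K^{-5}).
\end{equation}
By Lemma \ref{LEM:quartic}, the middle term is $K^{-1}$ times a conservative function. By Lemma \ref{LEM:low} at scale $\Ld^2K$, the sum $\dt\rho_\beta+\dx\rho_{\omega[\cdot,\cdot]\beta}$ is $K^{-3}$ times a conservative function. The definitions of $\pi$ and $b$ now give
\[\dt q_2-\dx p_2+4\nu\kappa^2\Im(f^1\overline{h^1})=\dt O_4(K^{-7})+\dx R_4(K^{-4})+R_6(K^{-7}).\]
Absorbing the first two terms defines $q^1$ and $p^1$ satisfying both \eqref{A} and \eqref{B}.

\smallskip\noindent\textbf{Step 4: normalization.}
Put $\Theta=\dx^{-1}q^1$ and
\[(f,h,g)=e^{-i\Theta}\big(f^1,h^1,\omega_2(D)f^1\big),\qquad q=\fint q^1,\qquad p=p^1-\dt\Theta.\]
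Equations \eqref{A} and \eqref{B} are invariant under this change. Since $q^1=O_2(K^{-3})$, the bounds for $f,g,h,q$ follow from \eqref{cov}.

Equations \eqref{B} and \eqref{Im} give $p^\circ=p_0^\circ+R_4(K^{-3})$. By \eqref{beta},
\[\pi(y,y)=2\nu\chi_{\Ld K}(z+y)^2-2\nu\kappa^2\omega_2(y)\wt\chi(y)^2.\]
Hence $\fint p=\fint p_0+R_4(K^{-4})$, which completes the proof.
\end{proof}

\subsection{The action}
Since $\|U\|_{L^2_x}\les\kappa\al\ll1$, the contraction principle gives a periodic matrix $G$ close to the identity such that
\[\dx G=UG-GX,\qquad \fint G=I,\qquad X:=\fint UG.\]
Periodicity of $\det G$ forces $\operatorname{tr}X=0$. The iteration preserves the real algebra of matrices of the shape displayed below, so we can write
\[G=\begin{pmatrix}\sA&\kappa\sB\\ \nu\kappa\bar\sB&\bar\sA\end{pmatrix},\qquad
X=\begin{pmatrix}i\tau&\kappa\zeta\\ \nu\kappa\bar\zeta&-i\tau\end{pmatrix},\qquad \tau\in\R.\]

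Put $Y=\fint\VV G$, $H=\dt G-\VV G+GY$, and $\mathsf R=X'-[Y,X]$. Then $\fint H=0$, and differentiation gives
\[\dx H=UH-HX+\mathcal EG-G\mathsf R.\]
Taking the mean yields $\mathsf R=\fint(UH+\mathcal EG)$. Hence $\|H\|_{L^\infty_x}\les\kappa\al\|H\|_{L^\infty_x}+\|\mathcal E\|_{L^1_x}$, and so $|\mathsf R|\les\|\mathcal E\|_{L^1_x}$.

The commutator does not change $\det X$. Therefore the quantity $J=|\zeta|^2-\nu\tau^2/\kappa^2$ satisfies
\begin{equation}\label{J}
J(t)=J(0)+O(\gamma).
\end{equation}
The off-diagonal entry of the equation for $X$ is
\begin{equation}\label{zeta}
\begin{gathered}
\zeta'=i\Omega_1\zeta-2i\tau c+\mathsf R_{12}/\kappa,\\
\Omega_1=\Re\fint p\sA+2\nu\kappa^2\Im\fint h\bar\sB,\qquad c=\fint\big(\tfrac i2p\sB+h\bar\sA\big).
\end{gathered}
\end{equation}

We now expand these quantities. The equation for $G$ reads
\begin{equation}\label{AB}
\dx\sA=i(\tfrac q2-\tau)\sA+\nu\kappa^2(f\bar\sB-\sB\bar\zeta),\qquad
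\dx\sB=i(\tfrac q2+\tau)\sB+f\bar\sA-\sA\zeta,
\end{equation}
with $\fint\sA=1$ and $\fint\sB=0$. In particular, $\zeta=\fint f\bar\sA$ and $i(\tau-\frac q2)=\nu\kappa^2\fint f\bar\sB$.

Put
\[\fm(t)=1+\sum_\xi\jb\xi^{-1}|\varphi_\xi(t)|\les\al,\qquad \mu_z=1+\|\fm\|_{L^2_t}.\]
Since $w$ is the same for all $z$ with $K(z)=K$, Young's inequality gives the second part of \eqref{key2}. From \eqref{AB},
\begin{align*}
|\tau|+\|\dx\sA\|_{L^2_x}&\les\epsilon^2+\kappa^2\al\|\sB\|_{L^\infty_x},\\
\|\sB-\dx^{-1}f\|_{L^\infty_x}&\les\kappa\al\|\sB\|_{L^\infty_x}+\al\|\dx\sA\|_{L^2_x}.
\end{align*}
Consequently,
\begin{equation}\label{maj}
\|\sB\|_{L^\infty_x}\les\fm,\qquad |\tau|+\|\dx\sA\|_{L^2_x}\les\kappa^2\al\fm,\qquad |\zeta-\varphi_0|\les\epsilon\fm+\epsilon^2\al.
\end{equation}
The first terms in the iteration of \eqref{AB} are
\begin{gather*}
\sB_1=\dx^{-1}\varphi,\qquad \tau_2=\nu\kappa^2\sum_{\xi\ne0}\frac{|\varphi_\xi|^2}{\xi},\qquad \sA_2=\nu\kappa^2\dx^{-1}(\varphi\bar\sB_1-\sB_1\bar\varphi_0),\\
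\zeta_3=\fint\varphi\bar\sA_2,\qquad \sB_3=\dx^{-1}(i\tau_2\sB_1+\varphi\bar\sA_2-\sA_2\varphi_0).
\end{gather*}
Substituting them into \eqref{AB} gives
\begin{equation}\label{rem}
\begin{aligned}
\|\dx(\sA-\sA_2)\|_{L^2_x}+|\tau-\tau_2|&\les\epsilon^2,\\
\|\dx(\sB-\sB_1-\sB_3)\|_{L^2_x}+|\zeta-\varphi_0-\zeta_3|&\les\epsilon^2\al.
\end{aligned}
\end{equation}
It follows that
\begin{equation}\label{Jexp}
J=|\varphi_0|^2+2\Re(\bar\varphi_0\zeta_3)-\nu\tau_2^2/\kappa^2+O(\gamma).
\end{equation}
The quartic terms here are $O(\epsilon\al^2)$. Combining \eqref{J}, \eqref{Jexp}, and \eqref{w3}, we obtain
\begin{equation}\label{crude}
|\ft u(z,t)|^2-|\ft u(z,0)|^2=O(\epsilon\al^2)\qquad\text{for all large }z.
\end{equation}

\subsection{The angle}
In \eqref{zeta}, replace $h$ by $i\dx g$ and integrate by parts. The quadratic part of $\Omega_1$ is
\[\fint p_0-2\nu\kappa^2\sum_{\xi\ne0}\omega_2(\xi)|\varphi_\xi|^2=\nu|\varphi_0|^2.\]
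By Lemma \ref{LEM:Lax} and \eqref{rem}, up to an error $O(\gamma)$ in $L^1_t$,
\begin{equation}\label{Om}
\Omega_1=\nu|\varphi_0|^2+\Re\fint p_0\sA_2-2\nu\kappa^2\Re\fint\omega_2(D)\varphi\cdot\dx\bar\sB_3.
\end{equation}
Similarly, put $c_3=\frac i2\fint p_0\sB_1-i\fint\omega_2(D)\varphi\cdot\dx\bar\sA_2$. Then $|c_3|\les\al^2\fm$ and
\[|c-c_3|\les\epsilon\al^3+\al\|p-p_0\|_{L^1_x}+\|h-i\dx g\|_{L^2_x}.\]
With \eqref{maj} and \eqref{rem}, this gives $\int|\tau c-\tau_2c_3|\,dt\les\gamma\mu_z$.

The cubic form $c_3$ is a sum of terms $\varphi_{\xi_1}\bar\varphi_{\xi_1+\xi_3}\varphi_{\xi_3}$ with bounded coefficients. The part with $\xi_1\xi_3=0$ is
\[-2\nu\kappa^2\varphi_0\sum_{\xi\ne0}\frac{\omega_2(\xi)|\varphi_\xi|^2}\xi.\]
Its contribution to $-2i\tau_2c_3$ is $i\Omega_2\varphi_0$, where
\[\Omega_2=4\nu\kappa^2\tau_2\sum_{\xi\ne0}\frac{\omega_2(\xi)|\varphi_\xi|^2}\xi\]
is real and $O(\epsilon\al^2)$.

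On the other terms $|\phi|\ges\kappa^{-2}|\xi_1\xi_3|$. Multiplying their coefficients by $i/\phi$ defines a form $\wt c=O(\kappa^2\al^3)$. Their sum equals $\wt c\,'+O(\kappa^2\al^2\|\Box\varphi\|_{L^2_x})$. Set
\[Z=\zeta+2i\tau_2\wt c,\qquad \Omega=\Omega_1+\Omega_2.\]
We have $|\tau_2|\les\kappa^2\al\fm$ and $|\tau_2'|\les\kappa^2\fm\|\Box\varphi\|_{L^2_x}$. By \eqref{w2} and Bernstein's inequality, $\Box\varphi$ is the sum of a term of size $\al^3$ in $L^2_{t,x}$ and a term of size $O(1)$ in $L^1_tL^2_x$. Hence $\int\fm\|\Box\varphi\|_{L^2_x}dt\les\al^3\mu_z$. These bounds, together with \eqref{zeta} and \eqref{maj}, prove \eqref{key1}.

It remains to integrate $\Omega$. By \eqref{Jexp} and \eqref{Om},
\[\Omega=\nu J+\mathcal Q(\varphi)\]
up to an error $O(\gamma)$ in $L^1_t$. Here $\mathcal Q$ is a real quartic form with coefficients $O(\kappa^2)$, supported on $\xi_1-\xi_2+\xi_3-\xi_4=0$. We split it according to whether $k_1k_3$ vanishes.

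\smallskip\noindent$\bullet$ \textbf{Terms with $k_1k_3\ne0$.}
Here $|\phi|\ges\kappa^{-2}|k_1k_3|$. For fixed $k_1$ and $k_3$, the sum of the products of four Fourier coefficients is bounded by the product of the $L^2$ norms. Integrating by parts in time and using \eqref{w3}, we bound the time integral of these terms by
\[\kappa^4\log^2K\,\big(\al^4+\al^3\|\Box\varphi\|_{L^1_tL^2_x}\big)\les\gamma\log^2K.\]

\noindent$\bullet$ \textbf{Terms with $k_1k_3=0$.}
These form a sum $\mathcal Q_0=\sum d(\xi,\xi')|\varphi_\xi|^2|\varphi_{\xi'}|^2$. Each term of $\mathcal Q$ either contains $\sA_2$ or its conjugate, or is a product of two sums with weights $1/\xi$. The two factors inside $\sA_2$ have distinct frequencies $\xi,\xi'$ and a coefficient $O(\kappa^2/|\xi-\xi'|)$. Therefore
\[|d(\xi,\xi')|\les\kappa^2\big(\jb{\xi-\xi'}^{-1}+\jb\xi^{-1}\jb{\xi'}^{-1}\big).\]
By \eqref{crude} at the frequencies $z+\xi$, and \eqref{w3}, each $|\varphi_\xi|^2$ varies by $O(\epsilon\al^2)$. Hence $\mathcal Q_0(t)-\mathcal Q_0(0)=O(\gamma\log K)$.

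\smallskip
Together with \eqref{J}, this gives
\[\int_0^t\Omega\,dt'=t\big(\nu J(0)+\mathcal Q_0(0)\big)+O(\gamma\log^2K).\]
Finally, use \eqref{Jexp} and replace $\varphi(0)$ by $\wt\chi(D)u(0)$. By \eqref{w3} this costs $O(\gamma)$. The result defines $\Omega_z^0$ and completes the proof of Proposition \ref{PROP:key}. \qed

\section{Ill-posedness}\label{SEC:ill}

In this section we prove Theorem \ref{THM:2}. Apart from \eqref{phi} and $\Box$, the notation is independent of the previous sections. We write $u_n$ for Fourier coefficients, and $\|\cdot\|_1$ for their $\ell^1$ norm.

Fix $\frac23<\s<\min(|s|,\frac23+10^{-3})$ and put $\eps=6\s-4$. Choose an integer $\mu$ such that $L=\mu^2$ satisfies $L^{\eps/2}\ge100$. Constants may depend on $L$. Put $N_l=L^l$ for $l\ge l_0$. The symbol $o(1)$ refers to $l_0\to\infty$, uniformly in $t\in[0,1]$ and in the truncation level $k$ below.

\subsection{A chain of resonances}
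Consider the triples
\[(a_{l,i})_{i=1}^3=(1,L,-L-1)N_l,\qquad (d_{l,j})_{j=1}^3=(L-\mu-1,\,2\mu,\,-L-\mu+1)N_l.\]
We call their entries \emph{active}. The only coincidences among them are $a_{l,2}=a_{l+1,1}$. We use two elementary facts.
\begin{itemize}
\item[(F1)] Distinct active frequencies satisfy $|n-n'|\ges\max(|n|,|n'|)$.
\item[(F2)] A nonzero signed sum of active frequencies has modulus $\ges$ the smallest of their moduli.
\end{itemize}
The second holds because the entries at level $l$ are multiples of $N_l$.

Drop the index $l$ for a moment. Both triples are the roots of cubics $X^3-PX-\text{const}$, with the same $P=(L^2+L+1)N_l^2$. So both have sum $0$, and both have sum of fourth powers $2P^2$. For $\{i,i',i''\}=\{1,2,3\}$, the phase \eqref{phi} of $(a_{i'},d_j,a_{i''})$ is
\[\phi_{ij}=2(P^2-Q_{ij}^2),\qquad Q_{ij}=a_i^2+a_id_j+d_j^2.\]
Now $Q_{ij}-P=(d_j-a_{i'})(d_j-a_{i''})$, and $\prod_i(d_j-a_i)$ is a nonzero number independent of $j$. Hence $\sum_{i,j}(Q_{ij}-P)^{-1}$ is a multiple of $\sum_{i,j}(d_j-a_i)=0$. It follows that
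\begin{equation}\label{coef}
\mathfrak c_l:=4\sum_{i,j}\frac1{\phi_{ij}}=\frac1P\sum_{i,j}\frac1{P+Q_{ij}}\sim N_l^{-4},\qquad \mathfrak c_l>0.
\end{equation}

Let $r_l$ be the vector on the active set which equals $1$ on the $a_{l,i}$, $-1$ on the $d_{l,j}$, and $0$ elsewhere. In the same way, any signed sextuple of active frequencies defines an integer vector $r$ with $\|r\|_1\le6$.

\begin{lemma}\label{LEM:gen}
For large $l_0$ there are numbers $I_n^0\sim|n|^{2\s}$, with $n$ active, such that $r_l\cdot I^0=0$ for all $l$ and the following holds. Let a signed sextuple have largest modulus $M$ and smallest modulus at least $M^{1/2}$. If its vector $r$ is neither $0$ nor any $\pm r_l$, then
\[\Big|\sum_nr(n)(n^4-\nu I_n^0)\Big|\ge M^{1/2}.\]
\end{lemma}

\begin{proof}
Choose the values at $a_{l,1},a_{l,3},d_{l,1},d_{l,2}$ independently and uniformly in $[N_l^{2\s},2N_l^{2\s}]$. Determine the value at $d_{l,3}$ by $r_l\cdot I^0=0$. It is positive and of the required size because $L$ is large.

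Each $r_l$ has four entries which it shares with no other $r_{l'}$. So the vector $r$ in the statement is not in the span of the $r_l$. Thus $r\cdot I^0$ is a nonzero integer combination of independent variables, each ranging over an interval of length $\ges M^\s$. The required inequality fails with probability $O(M^{1/2-\s})$. There are $O(l^5)$ sextuples with $M\sim N_l$, so the total probability of failure is $o(1)$.
\end{proof}

Define
\[u_0=\sum_n e_n\sqrt{I_n^0}\,e^{inx},\]
where $e_n=\nu$ if $n=d_{l,3}$ for some $l$, and $e_n=1$ otherwise. Then $\|u_0\|_{H^s}=o(1)$.

Fix $k>l_0$ and $\tau\in\{0,1\}$. From now on, only the frequencies of levels $l_0\le l\le k$ are called active, and all other frequencies are \emph{passive}. Let $\mathbf R$ be the matrix with rows $r_{l_0},\dots,r_k$. Then $\mathbf G=\mathbf R\mathbf R^T$ is tridiagonal, with diagonal entries $6$ and neighboring entries $1$. So $4\le\mathbf G\le8$.

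Define a vector $q^0$ by $q^0_{l_0}=\tau$ and $(\mathbf Gq^0)_l=0$ for $l<k$. By recursion, $|q_l^0|\le7^{l-l_0}$. The number $p=\nu(\mathbf Gq^0)_k$ satisfies $|p|\le7^{k+1-l_0}$.

Let $u$ be the solution whose datum is the active part of $u_0$, with the value $I^0_n$ at $n=a_{k,2}$ replaced by $I^0_n+p$. For either $\tau$, these data converge to $u_0$ in $H^s$ as $k\to\infty$. With $n_*=N_{l_0}$, we shall prove
\begin{equation}\label{goal}
u_{n_*}(t)=\sqrt{I^0_{n_*}}\,\Big(e^{-i(n_*^4-\nu I^0_{n_*}+\tau)t}+o(1)\Big),\qquad 0\le t\le1.
\end{equation}
This implies Theorem \ref{THM:2}. Indeed, take the two sequences given by $\tau=0$ and $\tau=1$, test their difference against a fixed bump in time times $e^{i(n_*^4-\nu I^0_{n_*})t-in_*x}$, and choose $l_0$ large.

\subsection{Normal form}
The Fourier coefficient $F(u)_n$ is the sum of $-|u_n|^2u_n$ and the monomials $u_{n_1}\bar u_{n_2}u_{n_3}$ with $k_1k_3\ne0$. Call such a monomial \emph{far} if
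\[\max(|k_1|,|k_3|)>c\max(|n_1|,|n_2|,|n_3|,|n|).\]
Let $F^{\rm near}$ be the rest of $F$. By (F1), we can choose $c$ and disjoint intervals $\mathcal I_a=\{|n-a|\le c'|a|\}$, for $a$ active, with the following property. A monomial of $F^{\rm near}$ involving the active frequency $a$ has all four frequencies in $\mathcal I_a$.

For dyadic $M$, let $F_M$ consist of the far monomials whose largest frequency has modulus in $(M/2,M]$. On these,
\begin{equation}\label{far}
|\phi|\ges M^3\min(|k_1|,|k_3|).
\end{equation}
Let $B_M$ be obtained from $\nu F_M$ by dividing each monomial by $\phi$. Put $F_{\le M}=F^{\rm near}+\sum_{M'\le M}F_{M'}$.

Start with $u^M=u$ at a very large $M$. Since $u$ is smooth, the terms above this scale are negligible in all estimates below. Define
\[u^{M/2}=u^M-B_M(u^M),\]
and let $v$ be the final function. All frequencies are multiples of $N_{l_0}$, so only scales $M\ges N_{l_0}$ occur. Write $v=v^{\rm act}+w$ for the active and passive parts. For active $a$, write $v_a=e_a\sqrt{I_a}\,e^{-i\theta_a}$.

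We argue by continuity in time, under the assumptions
\begin{equation}\label{boot}
\sup_M\|u^M-v\|_1\le1,\qquad \sum_n(N_{l_0}+|n|)^{1/4}|w_n|\le1,\qquad |I_a-I_a^0|\le|a|^\eps.
\end{equation}
Thus $u^M=v^{\rm act}+O(1)$ in $\ell^1$.

Consider a monomial of $B_M$ with three active inputs. Let $K_2\ge K_3$ be the two smaller moduli. By (F1), $|\phi|\ges M^3K_2$, so the monomial has size
\begin{equation}\label{three}
\les M^{\s-3}K_2^{\s-1}K_3^\s\les M^{3\s-4}(K_3/M)^{1/3}.
\end{equation}
With \eqref{far}, this gives
\[\|B_M(u^M)\|_1+\|dB_M(u^M)\|_{\ell^1\to\ell^1}\les M^{2\s-3}.\]
This improves the first bound in \eqref{boot} to $o(1)$. At $t=0$ the same estimate holds by downward induction on $M$. It shows that \eqref{boot} holds initially with room to spare, and that $w(0)$ is $o(1)$ in the weighted norm.

Write $\Box u^M=\nu F_{\le M}(u^M)+E^M$, and put $dB_M^\sharp[g]=i\,dB_M[-ig]$. Then
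\begin{align*}
E^{M/2}-E^M&=\mathcal Q_M(u^M)-dB_M^\sharp[E^M]+O_{\ell^1}(M^{5\s-6}),\\
\mathcal Q_M&=\nu\,dF_{\le M/2}[B_M]-\nu\,dB_M^\sharp[F_{\le M}].
\end{align*}
All these terms involve only frequencies $\les M$.

A monomial of $\mathcal Q_M$ has six \emph{legs}: five inputs and the output. It has one denominator $\phi$ satisfying \eqref{far}. Give each active leg its amplitude. If at most four legs are active, the resulting weight is $O(M^{4\s-3})$.

The same bound holds for the weight of five active legs when the sixth leg is arbitrary. To see this, note that each of $k_1,k_3$ is a signed sum of two of the legs, and also of the other four. One of these two sums avoids the sixth leg. Let $K$ be the smallest modulus among the five active legs. By (F2), $|\phi|\ges M^3K$, and the weight is
\[\les M^{4\s}K^\s M^{-3}K^{-1}\les M^{4\s-3}.\]

There are only $O(\log M)$ active frequencies below $M$. By downward induction,
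\[\Box v=\nu F^{\rm near}(v)+\sum_ME_M,\]
where $E_M=E^{M/2}-E^M$ has frequencies $\les M$ and, for active $a$,
\begin{equation}\label{EM}
\|E_M\|_1\les M^{-3/10},\qquad \bar v_a(E_M)_a=\bar v_a\mathcal Q_M(v^{\rm act})_a+O(M^{-3/10}).
\end{equation}

\subsection{The passive modes}
The terms $E_M$ contribute $o(1)$ to the weighted norm in \eqref{boot}. So do the monomials of $F^{\rm near}$ with only passive frequencies, since their frequencies are comparable.

It remains to work in one interval $\mathcal I_a$. Put $M=|a|$. In $\ell^1(\mathcal I_a)$ we have $w=O(M^{-1/4})$ and $\Box w=O(M^{2\s-1/4})$. Moreover,
\[\Box v_a=-\nu I_a^0v_a+O(M^{\s+\eps}).\]

The monomials with one active input have $|\phi|\ges M^2$. Divide them by $\phi$ and subtract the result from $w$. This changes $w$ by $O(M^{\s-5/2})$, and produces errors $O(M^{3\s-5/2})$ in its equation.

The remaining monomials couple $n$ and $n'=2a-n$ through the term $\nu v_a^2\bar w_{n'}$. Since $n^4+n'^4-2a^4\ges M^2\gg I_a^0$, the equation
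\[\nu(I_a^0)^2\beta^2-(n^4+n'^4-2a^4+2\nu I_a^0)\beta+\nu=0\]
has a real root $\beta=O(M^{-2})$. A direct computation shows that $w_n+\beta v_a^2\bar w_{n'}$ rotates with the real frequency $n^4-\nu\beta(I_a^0)^2$. The new errors are again $O(M^{3\s-5/2})$ in $\ell^1(\mathcal I_a)$.

Since $3\s-\frac52+\frac14<0$, all errors sum to $o(1)$ in the weighted norm. This improves the second bound in \eqref{boot} to $o(1)$.

\subsection{The active modes}
A nonresonant near monomial with output $a$ has at least two passive inputs. Hence, by \eqref{EM},
\begin{equation}\label{theta}
\theta_a'=a^4-\nu I_a+O(|a|^{-1/2}).
\end{equation}

For the action, consider $\sum_{n\in\mathcal I_a}|v_n|^2=I_a+O(|a|^{-1/2})$. The near monomials with all frequencies in $\mathcal I_a$ do not change this sum. The other near monomials which affect it are entirely passive, and contribute $O(|a|^{-1})$. Therefore
\[I_a(t)-I_a(0)=2\int_0^t\Im\sum_M\bar v_a\mathcal Q_M(v^{\rm act})_a\,dt'+O(|a|^{-3/10}).\]

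Each term on the right is a real multiple of $\sin(r\cdot\theta)$, where $r$ is the vector of its six legs. By \eqref{three}, its size is $\les M^\eps(K/M)^{1/3}$, where $K$ is the smallest modulus of a leg. There are $O(\log^5M)$ terms at scale $M$. Those with $K\les M^{1/2}$ are $O(M^{\eps-1/6})$. In the others we replace $I$ by $I^0$, with an error $O(M^{-1/2})$, and distinguish three cases.

If $r=0$, the term vanishes.

If $r$ is neither $0$ nor any $\pm r_l$, then $(r\cdot\theta)'$ is within $O(M^\eps)$ of a constant of modulus $\ges M^{1/2}$. This follows from Lemma \ref{LEM:gen}, \eqref{boot}, and \eqref{theta}. Integration by parts bounds the contribution by $O(M^{2\eps-1/2})$.

Finally, let $r=\pm r_l$. Take the output $d_{l,3}$; the other outputs are symmetric. The monomial $v_{a_1}v_{a_2}v_{a_3}\bar v_{d_1}\bar v_{d_2}$ arises by inserting an inner cubic monomial into an outer one. Both are far, since each involves distinct active frequencies. If the inner monomial has the larger scale, the contribution comes from $dF_{\le M/2}[B_M]$. Otherwise it comes from $dB_M^\sharp[F_{\le M}]$. Because the total phase is zero, in both cases the coefficient is the reciprocal of the inner phase.

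The inner inputs are $(a_{i'},d_j,a_{i''})$ with $j=1,2$, or $(d_1,a_i,d_2)$. Their phases are $\phi_{ij}$ and $\phi_{i3}$, respectively, and each choice occurs four times. So the total coefficient is the number $\mathfrak c_l$ in \eqref{coef}.

\smallskip
Put $\psi=\mathbf R\theta$ and
\[c_l=2\mathfrak c_l\prod_{r_l(n)\ne0}\sqrt{I_n^0}\sim N_l^\eps,\qquad q_l(t)=q_l^0+\int_0^tc_l\sin\psi_l\,dt'.\]
Taking the signs $e_n$ into account, we have proved
\begin{equation}\label{I}
\nu I_a(t)=\nu I_a(0)+\big(\mathbf R^T(q(t)-q^0)\big)_a+O(|a|^{-1/7}).
\end{equation}
Our choice of data gives $\nu(\mathbf RI(0))_l=(\mathbf Gq^0)_l+O(N_l^{-1/7})$ and $\psi_l(0)=O(N_l^{-1})$. Since $\sum_nr_l(n)n^4=0$, equations \eqref{theta} and \eqref{I} yield
\begin{equation}\label{chain}
q_l'=c_l\sin\psi_l,\qquad \psi_l'=-(\mathbf Gq)_l+O(N_l^{-1/7}).
\end{equation}

Let $\mathbf C=\operatorname{diag}(c_l)$ and $\mathbf M=\mathbf C^{1/2}\mathbf G\mathbf C^{1/2}$. In the variables $x=\mathbf C^{-1/2}q$ and $y=\mathbf C^{1/2}\psi$, the linear part of \eqref{chain} is $x'=y$, $y'=-\mathbf Mx$. It conserves
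\[\jb{\mathbf M^{1/2}x,x}+\jb{\mathbf M^{-1/2}y,y}.\]
We have $4\mathbf C\le\mathbf M\le8\mathbf C$, and the square root is operator monotone. So this quantity is comparable, uniformly in $k$, to
\[\mathcal N^2=\sum_l\big(c_l^{-1/2}q_l^2+c_l^{1/2}\psi_l^2\big).\]
Since $L^{\eps/2}\ge100$, we have $\mathcal N(0)=o(1)$. The errors in \eqref{chain} are also $o(1)$ in this norm. The nonlinear term $c_l(\sin\psi_l-\psi_l)$ has norm at most
\[\Big(\sum_lc_l^{3/2}\psi_l^6\Big)^{1/2}\le\mathcal N^3.\]
Hence $\mathcal N(t)\les o(1)+\int_0^t\mathcal N^3\,dt'$, and so $\mathcal N(t)=o(1)$. By \eqref{I} and the bound on $p$, we get $|I_a-I_a^0|\les|a|^{\eps/4}$. This improves the last bound in \eqref{boot}. Thus all our estimates hold on $[0,1]$.

The frequency $n_*$ belongs only to $r_{l_0}$. By \eqref{theta} and \eqref{I},
\[\theta_{n_*}'=n_*^4-\nu I_{n_*}^0+\tau-q_{l_0}+o(1).\]
By \eqref{chain}, in $\ell^2$,
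\[\int_0^tq\,dt'=-\mathbf G^{-1}\big(\psi(t)-\psi(0)\big)+o(1)=o(1).\]
Since also $\|u-v\|_1=o(1)$ and $I_{n_*}/I^0_{n_*}=1+o(1)$, we obtain \eqref{goal}. This completes the proof of Theorem \ref{THM:2}. \qed

\begin{thebibliography}{99}

\bibitem{BD} J.~Bourgain, C.~Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015), 351--389.

\bibitem{BLLZ} E.~Brun, G.~Li, R.~Liu, Y.~Zine, \emph{Global well-posedness of one-dimensional cubic fractional nonlinear Schr\"odinger equations in negative Sobolev spaces}, arXiv:2311.13370.

\bibitem{CP} A.~Choffrut, O.~Pocovnicu, \emph{Ill-posedness of the cubic nonlinear half-wave equation and other fractional NLS on the real line}, arXiv:1601.02000.

\bibitem{CKSTT1} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, T.~Tao, \emph{Sharp global well-posedness for KdV and modified KdV on $\R$ and $\T$}, J. Amer. Math. Soc. 16 (2003), 705--749.

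\bibitem{CKSTT2} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, T.~Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.

\bibitem{DFGGL} Y.~Deng, C.~Fan, S.~Guo, Z.~Guo, Y.~Luo, \emph{Sharp Strichartz estimates on the one-dimensional torus}, arXiv:2609.18670.

\bibitem{GO} Z.~Guo, T.~Oh, \emph{Non-existence of solutions for the periodic cubic NLS below $L^2$}, arXiv:1510.06208.

\bibitem{KT} T.~Kappeler, P.~Topalov, \emph{Global wellposedness of KdV in $H^{-1}(\T,\R)$}, Duke Math. J. 135 (2006), 327--360.

\bibitem{KV} R.~Killip, M.~Vi\c san, \emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. 190 (2019), 249--305.

\bibitem{Ko} Y.~Kodama, \emph{Optical solitons in a monomode fiber}, J. Statist. Phys. 39 (1985), 597--614.

\bibitem{Kw} C.~Kwak, \emph{Periodic fourth-order cubic NLS: local well-posedness and non-squeezing property}, arXiv:1708.00127.

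\bibitem{OTz} T.~Oh, N.~Tzvetkov, \emph{Quasi-invariant Gaussian measures for the cubic fourth order nonlinear Schr\"odinger equation}, Probab. Theory Related Fields 169 (2017), 1121--1168.

\bibitem{OTW} T.~Oh, N.~Tzvetkov, Y.~Wang, \emph{Solving the 4NLS with white noise initial data}, Forum Math. Sigma 8 (2020), e48.

\bibitem{OW} T.~Oh, Y.~Wang, \emph{Global well-posedness of the periodic cubic fourth order NLS in negative Sobolev spaces}, Forum Math. Sigma 6 (2018), e5.

\bibitem{TT} H.~Takaoka, Y.~Tsutsumi, \emph{Well-posedness of the Cauchy problem for the modified KdV equation with periodic boundary condition}, Int. Math. Res. Not. (2004), 3009--3040.

\bibitem{Tao} T.~Tao, \emph{Global well-posedness of the Benjamin--Ono equation in $H^1(\R)$}, J. Hyperbolic Differ. Equ. 1 (2004), 27--49.

\bibitem{ZS} V.~E.~Zakharov, A.~B.~Shabat, \emph{Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media}, Soviet Phys. JETP 34 (1972), 62--69.

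\end{thebibliography}

\end{document}
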